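# Irreducible compact symmetric spaces are rigid as Ricci shrinkers

Claude

*Autonomous unpublished manuscript*

## 1. Results

A *Ricci shrinker* is a complete Riemannian manifold with $\mathrm{Ric}+\nabla^2f=\frac12g$. Li and Zhang [LZ] proved that a shrinker Gromov–Hausdorff close to $\mathbb{CP}^N$ is isometric to it, extending Kröncke's result [Kr] for even $N$. We extend this to every irreducible symmetric space of compact type.

**Theorem 1.** *Let $(M^n,g)$ be a closed manifold with $\mathrm{Ric}=\frac12g$ whose universal cover is an irreducible symmetric space. There is $\epsilon>0$ such that every $n$-dimensional Ricci shrinker within Gromov–Hausdorff distance $\epsilon$ of $(M,g)$ is isometric to $(M,g)$.*

Positive Einstein metrics are shrinkers after rescaling. We therefore settle the rigidity problem left open by Koiso [K1, K2].

**Corollary 2.** *Every irreducible symmetric space of compact type is isolated in the moduli space of Einstein metrics.*

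Fang and Li [FL, Theorem 1.1] proved that $M\times\mathbb R^d$ is rigid in the pointed Gromov–Hausdorff sense whenever the closed Einstein manifold $M$ is rigid as a shrinker. This gives the following.

**Corollary 3.** *Let $M$ be as in Theorem 1 and $d\ge1$. An $(n+d)$-dimensional shrinker, based at a minimum of its potential and sufficiently close to $M\times\mathbb R^d$ in the pointed Gromov–Hausdorff sense, is isometric to $M\times\mathbb R^d$.*

**Previous results.** Spaces without infinitesimal deformations are rigid [K1, PS]. Among the other irreducible spaces, apart from $\mathbb{CP}^N$, the known results rest on second-order obstructions:

- $SU(N)$ with $N$ odd [BHMW];
- $\mathrm{Gr}_p(\mathbb C^N)$ with $N$ odd, as an Einstein metric [HSS1] (see [BHMW] for its conformal solitonic deformations);
- $SU(N)/SO(N)$ with $N$ odd, as an Einstein metric [HSS2].

Integrability to third order on Koiso's spaces is listed as open in the survey [SS].

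**What is new.** We compute the third-order obstruction in all remaining cases.

- Even Einstein rigidity is new for $SU(2j)$, $SU(2j)/SO(2j)$, $SU(2j)/Sp(j)$, $\mathrm{Gr}_p(\mathbb C^{2j})$ and $E_6/F_4$, excluding those of rank one.
- Shrinker rigidity is also new for $G_2$, the complex quadrics, $SO(2j)/U(j)$, $Sp(r)/U(r)$ and the two exceptional Hermitian symmetric spaces.

Reducible spaces are not treated here.

The proof evaluates the quartic term of Perelman's entropy by spectral decomposition. The use of integration by parts to constrain spectral measures in §4 is in the spirit of [BH].

## 2. Reduction to a quartic form

Rescale so that $\mathrm{Ric}=g$. We write $\int$ for the average over $M$, $(\cdot,\cdot)$ for the corresponding $L^2$ product, and $\Delta=\mathrm{tr}\nabla^2$. Let $\Delta_L$ be the nonnegative Lichnerowicz Laplacian, and put
$$\Omega=2-\tfrac12\Delta_L,\qquad \Gamma=(1-\Omega)^{-1},\qquad k=\tfrac{n-2}{2}.$$
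On a symmetric space $G/K$, the operator $\Delta_L$ is the Casimir operator of $G$ [K1], normalized to be $2$ on $\mathfrak g$. So $\Omega$ is defined on every $G$-module and commutes with equivariant maps. If $\Delta u=-2u$ and $\Delta v=-2v$, then $\Omega(uv)=\langle du,dv\rangle$.

### 2.1 The reduced entropy

Describe a pair $(\tilde g,f)$ by $(\tilde g,F)$, where $e^{-f}dV_{\tilde g}=e^{-F}dV_g$. Perelman's functional and its first variation are
$$W=\int(\tilde R+|df|_{\tilde g}^2+2f+2-n)e^{-F},\qquad \delta W=\int\big(\langle\Phi,\delta\tilde g\rangle_{\tilde g}+\Sigma\,\delta F\big)e^{-F},$$
where
$$\Phi=\tilde g-\widetilde{\mathrm{Ric}}-\tilde\nabla^2f,\qquad \Sigma=n-2f-\tilde R-2\tilde\Delta f+|df|_{\tilde g}^2 .$$
The critical points are the shrinkers, with $f$ suitably normalized. The quadratic part of $W$ at $(g,0)$ is
$$\mathcal Q(H,F)=-\tfrac12(H,(1-\Omega)H)+(F,(1-\Omega)F)+\tfrac12\|\mathrm{div}H+dF\|^2 .$$
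On the slice $\mathrm{div}H=0$ its kernel is $\mathcal K=\{(H,0):\mathrm{div}H=0,\ \Omega H=H\}$.

Lyapunov–Schmidt reduction on this slice ([PS], [FL, §3.1]) gives an analytic function
$$\mathcal E=2+\mathcal E_3+\mathcal E_4+\cdots$$
near $0\in\mathcal K$, with $\mathcal E_j$ homogeneous of degree $j$. Every nearby shrinker in the slice, other than $g$, gives a small nonzero critical point of $\mathcal E$.

**Lemma 4.** *Take a smooth curve $(g_s,F_s)$ through $(g,0)$ whose velocity equals $\mathbf v\in\mathcal K$ modulo Lie derivatives. Write*
$$\Phi=s^2T+\cdots,\qquad \Sigma=s^2\sigma+\cdots,\qquad W=2+s^3W_3+s^4W_4+\cdots.$$
*Then $\mathcal E_3(\mathbf v)=W_3$. If $T$ and $\sigma$ have no component with $\Omega=1$, then*
$$\mathcal E_4(\mathbf v)=W_4+\tfrac12(T,\Gamma T)-\tfrac14(\sigma,\Gamma\sigma).\tag{2.1}$$

*Proof.* Pulling back by a family of diffeomorphisms changes none of $T,\sigma,W_j$, so we may assume the velocity is $\mathbf v$. Diffeomorphism invariance also gives the Bianchi identity
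$$\mathrm{div}\,T=\tfrac12d\sigma.\tag{2.2}$$
Adding $s^2\mathbf w+O(s^3)$ to the curve leaves $W_3$ unchanged and adds $((T,\sigma),\mathbf w)+\mathcal Q(\mathbf w)$ to $W_4$.

This quadratic function of $\mathbf w$ is constant along $\mathcal K$ and along Lie derivatives. Hence the Lyapunov–Schmidt curve corresponds to one of its critical points. By (2.2), $\mathbf w=(\Gamma T,-\frac12\Gamma\sigma)$ is also a critical point. A quadratic function has at most one critical value, which gives (2.1). ∎

**Lemma 5.** *The origin is an isolated critical point of $\mathcal E$ if either*

1. *$\mathcal E_4(\mathbf v)\ne0$ whenever $\mathbf v\neq0$ and $\nabla\mathcal E_3(\mathbf v)=0$; or*
2. *$\mathcal E_3\equiv0$ and $\nabla\mathcal E_4$ vanishes only at $0$.*

*Proof.* Otherwise the curve selection lemma gives an analytic curve of critical points $c(s)=s^j\mathbf v+\cdots$ with $\mathbf v\ne0$. Then $\nabla\mathcal E_3(\mathbf v)=0$, and $\nabla\mathcal E_4(\mathbf v)=0$ if $\mathcal E_3\equiv0$. Since $\mathcal E=2$ along $c$,
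$$0=\langle\nabla\mathcal E(c),c\rangle-3(\mathcal E(c)-2)=\mathcal E_4(c)+O(|c|^5).$$
So $\mathcal E_4(\mathbf v)=0$. ∎

By [LLW, Theorem 1.1], applied as in [LZ, §1], $n$-dimensional shrinkers converging to $M$ in the Gromov–Hausdorff sense converge smoothly up to diffeomorphism. Put them in the slice on $M$ and lift them to the universal cover. **It therefore suffices to verify a hypothesis of Lemma 5 for simply connected $M$.**

### 2.2 The cases

Modulo Lie derivatives, $\mathcal K$ is the direct sum of the infinitesimal Einstein deformations and the conformal deformations $vg$ with $\Delta v=-2v$ [LZ, §2].

Koiso [K1] showed that infinitesimal Einstein deformations exist exactly on
$$SU(r)/SO(r),\quad SU(r),\quad SU(2r)/Sp(r)\quad(r\ge3),\qquad E_6/F_4,\tag{2.3}$$
and on $\mathrm{Gr}_p(\mathbb C^{p+q})$ with $p,q\ge2$. In each case they form a copy of $\mathfrak g$.

For conformal deformations we use the tables of small Casimir eigenvalues [K1, SW]. Among irreducible modules of a simple Lie algebra, only the adjoint has the Casimir eigenvalue of the adjoint. Only the $7$-dimensional module of $G_2$ has half that eigenvalue. Hence conformal deformations exist exactly on Hermitian symmetric spaces, where they form a copy of $\mathfrak g$, and on the group $G_2$.

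Projective spaces are covered by [LZ]. We treat $G_2$ and the Hermitian spaces other than Grassmannians in §4, the spaces (2.3) in §5, and Grassmannians in §6.

### 2.3 Two algebraic facts

Let $\pi$ be a $K$-invariant orthogonal projection of $S^2\mathfrak g$, and let $Y$ be an absolutely irreducible $G$-summand of multiplicity one. By Schur orthogonality, the $Y$-component of the section $x\mapsto\pi(\mathrm{Ad}_x^{-1}(X\otimes X))$ has squared norm
$$|(X\otimes X)_Y|^2\,\mathrm{tr}(\pi\,\mathrm{pr}_Y)/\dim Y.\tag{2.4}$$
Also $\langle\Omega(X\otimes X),X\otimes X\rangle=0$, because $[X,X]=0$.

For $N\ge4$, identify $\mathfrak{su}(N)$ with the traceless Hermitian matrices and put $\tau=\mathrm{tr}/N$. Then $S^2\mathfrak g=\mathbb R\oplus\mathfrak g\oplus Y_+\oplus Y_-$. Here $Y_\varepsilon$ ($\varepsilon=\pm1$) consists of the trace-free tensors that are symmetric, respectively skew, in both upper and lower indices. It has $\Omega=-2\varepsilon/N$ and dimension $N^2(N-\varepsilon)(N+3\varepsilon)/4$.

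The $\mathfrak g$-component of $X\otimes X$ is a nonzero multiple of the trace-free part $(X^2)_0$. Symmetrizing and removing traces gives
$$\langle(X\otimes X)_\varepsilon,(X'\otimes X')_\varepsilon\rangle=\frac{N^2}{2}B_\varepsilon,\qquad B_\varepsilon=\beta+\frac{\varepsilon\delta}N-\frac{2\gamma}{N(N+2\varepsilon)}+\frac{\alpha}{(N+\varepsilon)(N+2\varepsilon)},\tag{2.5}$$
where $\alpha=\tau(X^2)\tau(X'^2)$, $\beta=\tau(XX')^2$, $\gamma=\tau(X^2X'^2)$ and $\delta=\tau(XX'XX')$.

## 3. Variation formulas

Let $a=\tilde g^{-1}$ and $\mathsf A=\tilde\nabla-\nabla$. Then
$$(\widetilde{\mathrm{Ric}}+\tilde\nabla^2f)_{ij}=g_{ij}+\nabla_i\nabla_jF+e^F\nabla_l(e^{-F}\mathsf A^l_{ij})-\mathsf A^m_{il}\mathsf A^l_{mj}.$$
Taking the trace and integrating by parts gives
$$\begin{aligned}W=\int e^{-F}\Big[&\mathrm{tr}\,a-\log\det a-n+2F+2+a^{ij}\nabla_i\nabla_jF\\&-\tfrac14a^{ij}\mathrm{tr}(a^{-1}\nabla_ia\,a^{-1}\nabla_ja)+\tfrac12(a^{-1})_{im}\nabla_ja^{il}\nabla_la^{jm}\Big].\end{aligned}\tag{3.1}$$

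Suppose $a=1+sh$ with $\Omega h=h$, that $F=sF_1+s^2F_2+\cdots$, and that $\mathrm{div}(e^{-F}a)=0$ for all $s$. Then $\mathrm{div}\,h=dF_1$ and $h\nabla F_1+\nabla F_2=0$. Define symmetric tensors
$$B=h^{ij}\nabla_i\nabla_jh,\qquad D_{ij}=\langle\nabla_ih,\nabla_jh\rangle,\qquad E=\sum_i(\nabla_ih)^2,$$
$$J_{im}=\nabla_jh_{il}\nabla_lh_{jm},\qquad L_{il}=\mathrm{sym}(\nabla_jh_{im}\nabla_lh_{jm}).$$
Vary (3.1) and use $\nabla_j\nabla_lh_{jm}=(\nabla^2F_1+h+\frac12\Delta h)_{lm}$. The terms of order $s^2$ are
$$\begin{aligned}T&=\tfrac14D+\tfrac12(E+J-B)-L+\tfrac14\big(h\,\Delta h+(\Delta h)h\big),\\ \sigma&=-\tfrac12|h|^2+\tfrac14\mathrm{tr}E-\tfrac12\mathrm{tr}J-2F_2+|dF_1|^2 .\end{aligned}\tag{3.2}$$

Next consider the conformal change $(\tilde g,F)\mapsto(e^V\tilde g,F-V)$. With norms and $\Delta_f=\tilde\Delta-\tilde\nabla_{\tilde\nabla f}$ taken with respect to $\tilde g$, the standard conformal formulas give
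$$\begin{aligned}\hat\Phi&=\Phi+(e^V-1+\tfrac12\Delta_fV)\tilde g+\tfrac k2dV^2+df\,dV,\\ \hat\Sigma&=n-2f-2kV-e^{-V}\big(n-2f-\Sigma-\tfrac k2|dV|^2-\langle df,dV\rangle-\Delta_fV\big),\\ \hat W&=W+\int e^{-F}\big[-\tfrac k2|dV|^2-\langle df,dV\rangle+2f(e^V-1)+2k(Ve^V-e^V+1)\big].\end{aligned}\tag{3.3}$$
Here $dV^2=dV\otimes dV$, and $df\,dV$ is the symmetrized product.

## 4. Conformal deformations

Let $\Delta v=-2v$ with $v\ne0$, and put $A=\int v^2$. Write $[\psi]=(v^2,\psi(\Omega)v^2)$, and write $[\psi]'$ for the same expression without the constant mode $\Omega=2$.

Let $\mathrm{Rm}$ be the curvature action on symmetric tensors, so that $\mathrm{Rm}\,g=g$. Bochner's formula gives $\Omega(dv^2)=(\nabla^2v)^2+\mathrm{Rm}(dv^2)$. Together with $\int\Delta v^4=0$, this yields
$$[2-3\Omega]=0,\qquad \|dv^2\|^2=[\Omega^2],\qquad (dv^2,\Omega\,dv^2)=\tfrac14\big\|d|dv|^2\big\|^2=\tfrac12[\Omega^2(2-\Omega)].\tag{4.1}$$
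In particular $4A^2=[2-3\Omega]'$.

Apply (3.3) to $(g,0)$ with $V=sv$. We obtain
$$T=\tfrac12v^2g+\tfrac k2dv^2,\qquad \sigma=v^2+\tfrac k2(\Omega-2)v^2,\qquad W_3=\tfrac{2k}3\int v^3,\qquad W_4=\tfrac k4\int v^4.$$
When Lemma 4 applies, (2.1) and (4.1) give
$$\frac8k\mathcal E_4=\Big[\frac{3(2-\Omega)(1+\Omega)}{1-\Omega}\Big]+2kP,\qquad P=\tfrac12(dv^2,\Gamma dv^2)-\Big[\frac{(2-\Omega)^2}{4(1-\Omega)}\Big].\tag{4.2}$$

Write $\Gamma=1+\Omega+\Omega^2\Gamma$. The invariant part of $dv^2$ is $2Ag/n$, so (4.1) gives
$$P=[P_*]'-\frac{8A^2}n+\sum_{\Omega\ne2}\frac{\Omega^2\|(dv^2)_\Omega\|^2}{2(1-\Omega)},\qquad P_*=-\frac{\Omega(2-\Omega)(3-3\Omega+\Omega^2)}{4(1-\Omega)}.\tag{4.3}$$
Note that $2k\cdot8A^2/n\le2[2-3\Omega]'$. Accordingly, put
$$\Psi_0=\frac{3(2-\Omega)(1+\Omega)}{1-\Omega}-2(2-3\Omega).$$

### 4.1 The group $G_2$

Here $k=6$ and $v\in\mathbf7\otimes\mathbf7$. We have $S^2\mathbf 7=\mathbf1+\mathbf{27}$ and $\Lambda^2\mathbf7=\mathbf7+\mathbf{14}$. So $\Omega$ takes the values $2,1,\frac56,\frac12,0,-\frac13$ on $S^2(\mathbf7\otimes\mathbf7)$.

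The value $1$ occurs on a single irreducible summand. This summand injects into functions, because the character of $\mathbf7$ has nonzero third moment. Thus $\nabla\mathcal E_3(v)=0$ forces that component of $v\otimes v$ to vanish, and (4.2) applies.

The sum in (4.3) is then nonnegative, so $\frac8k\mathcal E_4\ge[\Psi_0+12P_*]'$. The nonconstant modes of $v^2$ have $\Omega=0$ or $-\frac13$. At these values $\Psi_0+12P_*$ equals $2$ and $-\frac52+\frac{259}{36}$. Hence $\mathcal E_4>0$.

### 4.2 Hermitian spaces: preliminaries

Let $m=n/2$, so $k=m-1$. The standard decomposition is $S^2\mathfrak g=\mathbb R\oplus Y_x\oplus Y_y\oplus Y_z$, with $\Omega$-eigenvalues $2$, $x=-2/t$, $y$ and $z=1-x-y$. The summand $Y_z$ is absent for $E_6$ and $E_7$.

| $M$ | $m$ | rank $r$ | $t$ | $y$ | $Y_z$ |
|---|---|---|---|---|---|
| quadric $Q_m$, $m\ge5$ | $m$ | $2$ | $m$ | $1-2/t$ | $\Lambda^4$ |
| $SO(2j)/U(j)$, $j\ge5$ | $j(j-1)/2$ | $\lfloor j/2\rfloor$ | $2j-2$ | $4/t$ | $S^2_0$ |
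| EIII | $16$ | $2$ | $12$ | $1/2$ | none |
| EVII | $27$ | $3$ | $18$ | $4/9$ | none |
| $Sp(r)/U(r)$, $r\ge2$ | $r(r+1)/2$ | $r$ | $r+1$ | $1/t$ | $\Lambda^2_0$ |

By the low-dimensional isomorphisms, the table covers all irreducible Hermitian spaces other than Grassmannians. The value $\Omega=1$ does not occur, so $\mathcal E_3\equiv0$ and (4.2) applies. Since $Y_z$ has no $K$-fixed vector, the nonconstant modes of $v^2$ have $\Omega\in\{x,y\}$.

Superscripts $\pm$ denote the parts of a tensor that are invariant or anti-invariant under the complex structure. Since $v$ is a Killing potential,
$$(dv^2)^-=\tfrac12(\nabla^2(v^2))^-,\qquad \mathrm{div}\,(dv^2)^+=-v\,dv.$$
If $\Delta\psi=-c\psi$, then $\|(\nabla^2\psi)^+\|^2=\frac{c^2}2\|\psi\|^2$ and $\|(\nabla^2\psi)^-\|^2=(\frac{c^2}2-c)\|\psi\|^2$. Take $\psi=(v^2)_\Omega$ with $\Omega\ne2$. Using Cauchy–Schwarz against $(\nabla^2\psi)^+$ for the second statement, we get
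$$\|(dv^2)^-_\Omega\|^2=\tfrac12(2-\Omega)(1-\Omega)\|(v^2)_\Omega\|^2,\qquad \|(dv^2)^+_\Omega\|^2\ge\tfrac12\|(v^2)_\Omega\|^2.\tag{4.4}$$
The first identity gives
$$P=\tfrac12\big((dv^2)^+,\Gamma(dv^2)^+\big)-\Big[\frac{2-\Omega}{4(1-\Omega)}\Big].\tag{4.5}$$

### 4.3 The first four rows

Here $x,y,z<1$. Inserting (4.4) into (4.3) gives
$$\frac8k\mathcal E_4\ge[\Psi]',\qquad \Psi=\Psi_0+k\big((1-\Omega)^3-1\big).$$
For quadrics, $t\ge5$ gives $\Psi(x)\ge3-\frac{32}5+\frac{24}5>0$ and $\Psi(y)\ge3t-1-(t-1)>0$. So $\mathcal E_4>0$.

In rows two to four we have
$$m\ge10,\qquad y\le\tfrac12,\qquad 0<x+y\le\tfrac13,\qquad xy=-\frac{1+x+y}{m}.$$
Let $\mu$ be the normalized spectral measure of $(dv^2)^-$ on $\{x,y\}$, and let $\omega$ be its mean. Then $-\omega$ is a weighted average of holomorphic sectional curvatures, because $\Omega(dv^2)^-=\mathrm{Rm}(dv^2)^-$. By the polysphere theorem these curvatures are at least $2/(tr)\ge1/m$. Thus $\omega\le-1/m$.

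Put $\theta=\Omega/((2-\Omega)(1-\Omega))$. For $\Omega<1$ we have $(1+\Omega)/(1-\Omega)^2\ge1+3\Omega$ and $2-3\Omega\le(2-\Omega)(1-\Omega)$. Hence
$$\frac{\Psi}{(2-\Omega)(1-\Omega)}\ge1+9\Omega-k(\Omega+\theta).\tag{4.6}$$
On $\{x,y\}$, the function $\theta$ agrees with the affine function
$$\frac{\Omega-xy}{(1-x)(1-y)}-\frac{2\Omega-xy}{(2-x)(2-y)},$$
which is increasing since $\theta(x)<0<\theta(y)$. Its value at $-1/m$ is
$$\frac1m\Big(\frac{x+y}{(1-x)(1-y)}+\frac{1-x-y}{(2-x)(2-y)}\Big)\le\frac1m\Big(\frac23+\frac13\Big).$$
So the $\mu$-mean of (4.6) is at least $1-\frac9m-(k-9)(\omega+\frac1m)>0$. By (4.4), $\mathcal E_4>0$.

### 4.4 The spaces $Sp(r)/U(r)$

Here $z>1$ and $\mathcal E_4$ need not be definite, so we use Lemma 5(2). Write $v=\langle X,\cdot\rangle$ on the unit adjoint orbit $M$. Take $X$ in a Cartan subalgebra, with coordinates satisfying $\sum X_i^2=1$. Put $\vartheta=\sum X_i^4-1/r$ and $d=\dim\mathfrak g=r(2r+1)$.

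For each summand $Y_c$, let $a_c(\vartheta)=|(X\otimes X)_c|^2$. Let $m^2b_c=\mathrm{tr}(\pi\,\mathrm{pr}_c)$, where $\pi$ projects onto the $(1,1)$ part of $S^2\mathfrak p$ and $\mathfrak p$ is the isotropy module. By (2.4),
$$\|(v^2)_c\|^2=\frac{a_c(\vartheta)a_c(0)}{\dim Y_c},\qquad \|(dv^2)^+_c\|^2=\frac{a_c(\vartheta)b_c}{\dim Y_c}.$$

| $c$ | $\dim Y_c$ | $a_c(\vartheta)$ | $b_c$ |
|---|---|---|---|
| $2$ | $1$ | $1/d$ | $2/(md)$ |
| $x$ | $dt(2r+3)/6$ | $\frac t{3r}+\frac\vartheta3$ | $1/3$ |
| $y$ | $r(r-1)(2r-1)(2r+3)/3$ | $\frac{4t(r-1)}{3d}-\frac{(t+3)\vartheta}{3t}$ | $\frac23-\frac2{md}-\frac{m-1}{m^2}$ |
| $z$ | $(r-1)(2r+1)$ | $\vartheta/t$ | $(m-1)/m^2$ |

The first row is immediate. The second comes from total symmetrization into $Y_x=S^4\mathbb C^{2r}$. The other $a_c$ follow from $\sum a_c=1$ and $\sum c\,a_c=0$. Then $b_y$ follows from $\|(dv^2)^+\|^2=\frac12[\Omega^2]$ at $\vartheta=0$, and $b_z$ from $\sum b_c=1$.

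By (4.2) and (4.5),
$$\begin{aligned}\frac8k\mathcal E_4&=\sum_c\frac{a_c(\vartheta)}{\dim Y_c}\cdot\frac{kb_c+a_c(0)(2-c)(3+3c-k/2)}{1-c}\\&=\frac{4k}{dr^2(r+3)(2r-1)(2r+3)}\Big(\frac{11r^3+33r^2+48r+32}{r(r+1)}-\vartheta\,\frac{2r^4+7r^3-5r^2+24r+32}{r-1}\Big).\end{aligned}$$

So $\mathcal E_4$ is a combination of $|X|^4$ and $\sum X_i^4$ in which the second coefficient is nonzero. At a nonzero critical point, $\mathcal E_4=0$ and all nonzero $X_i^2$ are equal. If $j$ coordinates vanish, then $\vartheta=\frac1{r-j}-\frac1r$, and $\mathcal E_4=0$ becomes
$$(11-2j)r^4+(22-20j)r^3+(15-24j)r^2-(16+34j)r-(32+40j)=0.$$

For $r\ge2$, the left side is positive if $j=0$ and negative if $j\ge6$. For $j=1,\dots,5$, Descartes' rule shows that it has exactly one positive root. These roots lie in $(2,3)$, $(4,5)$, $(9,10)$, $(20,21)$ and $(79,80)$ respectively. None is an integer, so Lemma 5(2) applies.

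## 5. The Jordan family

For the spaces (2.3), $\mathfrak p$ is the trace-free part of the Jordan algebra of Hermitian $r\times r$ matrices over $\mathbb A=\mathbb R,\mathbb C,\mathbb H,\mathbb O$, with $r=3$ for $\mathbb O$. Put $b=r\dim\mathbb A$ and $c=(r-2)(b+4)/(4r)$.

Let $\mathsf L_\xi$ denote Jordan multiplication by $\xi$. Compressing $c^{-1/2}\mathsf L_\xi$ to $\mathfrak p$ defines an isometric embedding $\iota:\mathfrak p\to S^2\mathfrak p$. The infinitesimal Einstein deformations are the tensors $h=\iota(\xi)$, where $\xi$ is the Killing field of some $X\in\mathfrak g$ (Gasqui–Goldschmidt; see [HSS2, §3]). They satisfy
$$\mathrm{div}\,h=0,\qquad \nabla_{(i}h_{jl)}=0,\qquad \Delta h=-h,\qquad \mathrm{Rm}\,h=\tfrac12h.$$

Define $\Lambda$ on $S^2\mathfrak p$ by $\Lambda(\xi\otimes\xi)=\iota(\xi)^2$. Let $\Pi_0$ and $\Pi_1$ be the projections onto $\mathbb Rg$ and $\iota(\mathfrak p)$. The Jacobi operator is $\mathrm{Rm}(\xi\otimes\xi)=\frac4b(\mathsf L_{\xi^2}-\mathsf L_\xi^2)$, and therefore
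$$c\Lambda=c\Pi_1+\tfrac nr\Pi_0-\tfrac b4\mathrm{Rm}-\tfrac1r.$$
The eigenvalues $\rho$ of $\mathrm{Rm}$ come from the Casimir operator of $K$, which equals $2-2\mathrm{Rm}$. The eigenvalues $\lambda$ of $\Lambda$ then follow. The summand $V_2$ is absent if $r=3$.

| summand of $S^2\mathfrak p$ | $\mathbb R$ | $\mathfrak p$ | $V_1$ | $V_2$ |
|---|---|---|---|---|
| $\rho$ | $1$ | $1/2$ | $-2/b$ | $1/r$ |
| $\lambda$ | $1$ | $1-\frac{br+8}{2(r-2)(b+4)}$ | $\frac2{b+4}$ | $-\frac1{r-2}$ |

Use the curve $a=1+sh$, $F=0$, and put $\Theta=\xi\otimes\xi$. The Killing equations give
$$D=(\Omega-\mathrm{Rm})\Theta,\quad E=\Lambda D,\quad B=-\tfrac12\Pi_1\Theta,\quad J=\tfrac12D-E,\quad L=-\tfrac12D.$$
By (3.2),
$$T=(\Omega-\mathrm{Rm}+\tfrac14\Pi_1-\tfrac12\Lambda)\Theta,\qquad\sigma=\tfrac12(\Omega-2)\mathrm{tr}\,\Theta.$$
Expand (3.1), using $\int\Delta\,\mathrm{tr}\,h^4=0$ and $\int h^{ij}\nabla_i\nabla_j\mathrm{tr}\,h^3=0$. This gives $W_4=(h^2,\frac12J-\frac14B)$.

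The cubic term satisfies
$$3\mathcal E_3=-(T,h)=(\tfrac12\lambda_{\mathfrak p}-\tfrac34)\int\langle\iota(\xi)\xi,\xi\rangle.$$
For $E_6$ it vanishes, as there is no invariant cubic. On each $\mathfrak{su}$ factor it is a nonzero multiple of $\mathrm{tr}X^3$, because that invariant restricts to the Jordan cubic form on $\mathfrak p$. So in these cases $\nabla\mathcal E_3=0$ means that each matrix component of $X$ has scalar square, as in [BHMW, HSS2]. A nonzero solution requires even matrix size.

Whenever $\nabla\mathcal E_3=0$, the tensor $\Theta$ has no component with $\Omega=1$. By (2.1), $\mathcal E_4$ is the sum, over joint eigenspaces, of the squared norm of the component of $\Theta$ times
$$\frac{\lambda(1-2\lambda)(\Omega-\rho)}4+\frac{\lambda\Pi_1}8+\frac{(\Omega-\rho+\Pi_1/4-\lambda/2)^2}{2(1-\Omega)}-\frac{n\Pi_0(2-\Omega)^2}{16(1-\Omega)}.\tag{5.1}$$
We compute these norms, up to a common positive factor, from (2.4). We also use that the compression of $\Omega$ to $S^2\mathfrak p\subset S^2\mathfrak g$ is $\mathrm{Rm}$, which is the formula for $D$ at a point where $\nabla\xi=0$.

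### 5.1 The spaces $SU(r)/SO(r)$ and $SU(2r)/Sp(r)$

Put $t=r\ge4$ and $t=-2r\le-6$ respectively, so that $n=(t-1)(t+2)/2$. Relabel $V_1,V_2$ as $V',V''$, with
$$(\rho,\lambda,\dim)=\Big(-\frac2t,\frac2{t+4},\frac{t(t^2-1)(t+6)}{24}\Big),\qquad\Big(\frac1t,\frac{-1}{t-2},\frac{t(t+1)(t+2)(t-3)}{12}\Big).$$
By (2.5), the ratios $|(X\otimes X)_Y|^2/\dim Y$ are proportional to $t^2$ for $\Omega=2$, and to $w_\pm=2(t\pm2)/(t\pm3)$ for $\Omega=\mp2/t$.

The component of $\xi\otimes\xi\in S^2\mathfrak p$ with $\Omega=2/t$ is the Weyl part of its Kulkarni–Nomizu square, or the symplectic analogue. So only $V''$ meets this eigenspace. Each $K$-type therefore meets at most two eigenspaces, and the proportions are fixed by the mean value $\rho$.

| type | $\Omega$ | weight |
|---|---|---|
| $\mathbb R$ | $2$ | $t^2(t+2)/(2t+2)$ |
| $\mathbb R$ | $-2/t$ | $w_+t/(2t+2)$ |
| $\mathfrak p$ | $-2/t$ | $w_+t(t-1)/4$ |
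| $V'$ | $-2/t$ | $w_+\dim V'$ |
| $V''$ | $-2/t$ | $\frac14w_+\dim V''$ |
| $V''$ | $2/t$ | $\frac34w_-\dim V''$ |

Write $\lambda=\lambda_{\mathfrak p}=\frac12+\frac2{t+4}-\frac1{t-2}$. After multiplication by $t+3$, the contributions of $\mathbb R,\mathfrak p,V',V''$ are
$$\frac{-5t^3-16t^2+18t+52}{16},\qquad\frac{t-1}{16}\Big(\lambda^2(3t^2+12t+16)+\lambda(t^2+4t-8)+\frac{(t+8)^2}4\Big),$$
$$\frac{t^2(t^2-1)(t+6)}{24(t+4)^2},\qquad\frac{(t+1)(t+2)(26t^3-99t^2+168t-144)}{96(t-2)^2}.$$
Adding them and dividing by $t+3$ shows that $\mathcal E_4$ is a positive multiple of
$$\frac{t^2(t^2-1)(3t+4)}{32(t+3)(t-2)^2}>0.$$

### 5.2 The group $SU(r)$

Let $\alpha,\beta$ be the squared norms of the left- and right-invariant parts of $\xi$. On the square of each part $\Omega=2\mathrm{Rm}$, and on their product $\Omega=0$. The weights are:

- $(\alpha+\beta)^2/n$ for the type $\mathbb R$ at $\Omega=2$;
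- $(\alpha^2+\beta^2)\frac{r+2\varepsilon}{2(r+\varepsilon)}$ for the type $Y_\varepsilon$, which has $\rho=-\varepsilon/r$, at $\Omega=2\rho$;
- $4\alpha\beta\dim V/n^2$ for each type $V$ at $\Omega=0$.

Summing (5.1) gives
$$\frac{r^2(\alpha^2+\beta^2)}{2(r^2-4)^2}-\frac{r^2\alpha\beta}{4(r^2-1)(r^2-4)}>0.$$

### 5.3 The space $E_6/F_4$

Here $S^2\mathfrak g=\mathbf1+\mathbf{650}+\mathbf{2430}$, with $\Omega=2,\frac12,-\frac16$. Since $X\otimes X$ has mean $\Omega$-value zero, the ratios $|(X\otimes X)_Y|^2/\dim Y$ are $40:1:1$.

The type $\mathbb R$ has the fraction $26/78$ of its weight in $\mathbf 1$, and $\dim V_1=324$. The mean values $\rho$ then force the following weights.

| (type, $\Omega$) | $(\mathbb R,2)$ | $(\mathbb R,\frac12)$ | $(\mathfrak p,\frac12)$ | $(V_1,-\frac16)$ | $(V_1,\frac12)$ |
|---|---|---|---|---|---|
| weight | $40/3$ | $2/3$ | $26$ | $567/2$ | $81/2$ |
| value of (5.1) | $-3/8$ | $-99/16$ | $127/784$ | $79/16464$ | $2179/7056$ |

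The weighted sum is $1755/196>0$. Thus Lemma 5(1) holds for all the spaces (2.3).

## 6. Grassmannians

Let $M=\mathrm{Gr}_p(\mathbb C^N)$ with $N=p+q$ and $p,q\ge2$. Put
$$m=pq,\qquad k=m-1,\qquad\nu=p-q,\qquad A=\frac m{N^2-1}.$$
Einstein and conformal deformations are both present here, and they interact.

### 6.1 An explicit curve

Let $S$ be the tautological bundle and $Q=S^\perp$, so that $T^{1,0}M=\mathrm{Hom}(S,Q)$. A traceless Hermitian matrix $X$ has blocks $X_S$, $X_Q$, $X^+:S\to Q$ and $X^-=(X^+)^*$. For $Y\in T^{1,0}M$,
$$\nabla_YX_S=X^-Y,\qquad\nabla_YX^-=0,\qquad\nabla_{\bar Y}X^-=Y^*X_Q-X_SY^*.\tag{6.1}$$
If $Y$ runs through a Hilbert–Schmidt orthonormal basis, then $Y/\sqrt N$ is a unitary frame. Contractions are computed from $\sum Y^*ZY=\mathrm{tr}Z$ and $\sum YZY^*=\mathrm{tr}Z$. The function $u_X=\mathrm{tr}X_S$ satisfies $\Delta u_X=-2u_X$ and $\int u_X^2=A\tau(X^2)$.

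Fix traceless Hermitian matrices $C,U$, and set
$$u=u_C,\quad v=u_U,\quad t_j=\mathrm{tr}\,C_S^j,\quad hZ=ZC_S,\quad\ell=\log\det(1+sC_S),$$
$$\eta=\langle h,\nabla^2v\rangle=-\tfrac2N\big(uv+q\,\mathrm{tr}(C_SU_S)\big).$$
Take $a=1+sh$ and $F=p\ell$, and then make the conformal change $V=sv$. The velocity $(vg-h,\,pu-v)$ lies in the kernel of $\mathcal Q$.

By (6.1), $\mathrm{div}\,h=p\,du$ and $a\nabla\ell=s\nabla u$. So, before the conformal change,
$$\mathrm{div}(e^{-F}a)=0,\qquad f=\nu\ell,\qquad \Delta_fV=-2V+s^2\eta.$$
The last two terms of (3.1) add up to $-\frac k2s\langle du,d\ell\rangle$. Integrating by parts in (3.1) and (3.3) gives the exact formula
$$W=\int e^{-p\ell}\Big[2+(3q-\tfrac1p)su+\nu\ell(2e^V-2V+s^2\eta)+k\big(2Ve^V-2e^V+2-V^2+\tfrac12s^2V\eta\big)\Big].$$
Its Taylor coefficients are
$$W_3=\int\Big[-\tfrac{2q}3t_3+(p^2-\tfrac{m+1}2)ut_2+p(\tfrac k2+\tfrac{2p^2}3)u^3+\nu u(\eta+v^2)+k(\tfrac12v\eta+\tfrac23v^3)\Big],$$
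$$\begin{aligned}W_4=\int\Big[&\tfrac q2t_4+\tfrac{m+1-2p^2}3ut_3+\tfrac{2m-p^2}4t_2^2+p(\tfrac12-p^2)u^2t_2-p^2(\tfrac k6+\tfrac{p^2}4)u^4\\&-\nu(\tfrac12t_2+pu^2)(\eta+v^2)+\tfrac{\nu-2pk}3uv^3-\tfrac{pk}2uv\eta+\tfrac k4v^4\Big].\end{aligned}\tag{6.2}$$

From (6.1), with $t_0=p$, we have $\nabla t_j=jh^{j-1}\nabla u$ and
$$\tfrac N{2j}\Delta t_j=-ut_{j-1}-qt_j+\tfrac N2\sum_{i=0}^{j-2}t_i\langle\nabla u,h^{j-2-i}\nabla u\rangle.\tag{6.3}$$
These identities eliminate $t_3$ and $t_4$:
$$\begin{gathered}q\int t_3=\int\big[(\tfrac{Np}2-1)ut_2+\tfrac N2u^3\big],\qquad\int ut_3=\tfrac34(t_2,(2-\Omega)t_2),\\ q\int t_4=(\tfrac{Np}3-1)\int ut_3+\tfrac N4(t_2,(2+\Omega)u^2).\end{gathered}\tag{6.4}$$

We also have $t_2=\mathrm{tr}(C^2)_S-\frac N2\Omega u^2$. Together with (6.3) for $j=2$, this determines the components of $u^2$ and $t_2$. Put $u'=u_{(C^2)_0}$.

| summand | $\Omega$ | component of $u^2$ | component of $t_2$ |
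|---|---|---|---|
| $\mathbb R$ | $2$ | $A\tau(C^2)$ | $\frac{Np-1}qA\tau(C^2)$ |
| $\mathfrak g$ | $1$ | $\frac{-2\nu}{N^2-4}u'$ | $\frac{2Np-4}{N^2-4}u'$ |
| $Y_\varepsilon$ | $-2\varepsilon/N$ | $(u^2)_\varepsilon$ | $\varepsilon(u^2)_\varepsilon$ |

Polarization gives the components of $uv$ and $\eta$. Substituting in $W_3$ yields
$$\mathcal E_3=\frac{A}{3(N^2-4)}\Big((k-\nu)^2\,\tau\big((U-C)^3\big)-(k+\nu)^2\,\tau\big((U+C)^3\big)\Big).$$

Both coefficients are nonzero, since $k^2-\nu^2=(p^2-1)(q^2-1)$. This cubic is therefore invariant under no nonzero translation. So the map from $(C,U)$ to $\mathcal K$ is injective, and it is bijective by dimension.

Moreover, $\nabla\mathcal E_3=0$ holds exactly when both $(U\pm C)^2$ are scalar, that is, when
$$C^2+U^2\ \text{ and }\ CU+UC\ \text{ are scalar.}\tag{6.5}$$
For odd $N$ this forces $C=U=0$. From now on $N$ is even and (6.5) holds.

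### 6.2 The sources $T$ and $\sigma$

Regard the $+$ part of a tensor as an endomorphism of $T^{1,0}M$, and the $-$ part as a quadratic form on it. Put
$$\mathsf RZ=\mathrm{tr}(C^-Z)C^+,\quad \mathsf P_SZ=ZC^-C^+,\quad \mathsf P_QZ=C^+C^-Z,\quad\Xi(Z)=\mathrm{tr}(C^-ZC^-Z).$$
By (6.1), the tensors in (3.2) are
$$D^+=\tfrac{2q}N\mathsf P_Q,\qquad D^-=2q\,\Xi,\qquad E=\tfrac12|du|^2+\tfrac pN\mathsf P_S,$$
$$J^+=\tfrac1N\mathsf R=(du^2)^+,\qquad J^-=p\,\Xi,\qquad L=du^2,\qquad B=h\,\Delta h=(\Delta h)h.$$
Define
$$w=k(u^2+v^2)+2\nu uv,\qquad \mathcal D=k(du^2+dv^2)+2\nu\,du\,dv,$$
$$\varphi=\tfrac12(\Omega u^2+v^2+\eta),\qquad\chi=(m+1)u^2-Nt_2.$$
Then (3.2), (3.3) and (6.3) give
$$T=\tfrac12\mathcal D+\varphi g+T_*,\qquad\sigma=\tfrac12(\Omega-2)w+2\varphi+(1-\Omega)\chi,$$
where
$$T_*^+=-\tfrac m4(\nabla^2(u^2))^\circ,\qquad T_*^-=-\tfrac14(\nabla^2\chi)^-.$$
Here $\circ$ denotes the part in $\mathrm{End}_0S\otimes\mathrm{End}_0Q$.

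By (6.5), none of $w,\mathcal D,\varphi$ has a component with $\Omega=1$. Neither does $T_*$, since its $K$-types do not occur in $\mathfrak g$. So Lemma 4 applies.

The pairs $(\mathcal D,(\Omega-2)w)$ and $(\varphi g,2\varphi)$ each satisfy (2.2), and $\mathrm{div}(\nabla^2\chi)^-=-d(1-\Omega)\chi$. Hence
$$\mathrm{div}\,T_*^+=\mathrm{div}\,T_*^-=\tfrac14d(1-\Omega)\chi.$$
The tensors $\mathcal D$ and $\frac12\nabla^2w$ have the same $\circ$ and $-$ parts. Integration by parts therefore gives
$$\tfrac12(\mathcal D+T_*,\Gamma T_*)=\tfrac1{16}\big(\chi,(2-\Omega)(mu^2+\chi-4w)\big)_*,$$
where the subscript $*$ omits the component $\Omega=1$. Formula (2.1) becomes
$$\mathcal E_4=\tfrac14P+(w+k\varphi,\Gamma\varphi)-(\varphi,\chi)+\tfrac1{16}\big(\chi,\,m(2-\Omega)u^2+(3\Omega-2)\chi\big)_*+W_4.\tag{6.6}$$
Here $P$ is the expression (4.5), with $dv^2$ and $v^2$ replaced by $\mathcal D$ and $w$.

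### 6.3 Evaluation

By (2.4) and (2.5),
$$\big((u_X^2)_\varepsilon,(u_{X'}^2)_\varepsilon\big)=\frac{A(p+\varepsilon)(q+\varepsilon)}{(N+2\varepsilon)(N+3\varepsilon)}B_\varepsilon,\qquad\big(u_{(X^2)_0},u_{(X'^2)_0}\big)=A(\gamma-\alpha).\tag{6.7}$$

By Schur's lemma, the two ratios $\|(du_X^2)^+_\varepsilon\|^2/\|(u_X^2)_\varepsilon\|^2$ do not depend on $X$. Take $X^2=1$. The last two identities of (4.1), with the first identity of (4.4), give two linear equations for these ratios. The solution is
$$\frac{(N+2\varepsilon)\big((N+\varepsilon)m-N+\varepsilon\big)}{N^2(p+\varepsilon)(q+\varepsilon)}.$$
Consequently
$$P=-\frac1m\Big(\int w\Big)^2+\sum_{\varepsilon=\pm1}\Big(\frac{(N+\varepsilon)m-N+\varepsilon}{2N(p+\varepsilon)(q+\varepsilon)}-\frac{N+\varepsilon}{2(N+2\varepsilon)}\Big)\|w_\varepsilon\|^2.\tag{6.8}$$

Put
$$x=\tau(U^2),\quad y=\tau(CU),\quad z=\tau(C^2),\quad\kappa=xz-y^2,\quad\zeta=\tau(C^4)-z^2.$$
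Under (6.5), the polarized invariants in (2.5) take the following values.

| pair | $\alpha$ | $\beta$ | $\gamma$ | $\delta$ |
|---|---|---|---|---|
| $u^2,u^2$ | $z^2$ | $z^2$ | $z^2+\zeta$ | $z^2+\zeta$ |
| $v^2,v^2$ | $x^2$ | $x^2$ | $x^2+\zeta$ | $x^2+\zeta$ |
| $u^2,v^2$ | $xz$ | $y^2$ | $xz-\zeta$ | $2y^2-xz+\zeta$ |
| $uv,uv$ | $y^2$ | $(xz+y^2)/2$ | $y^2$ | $xz-\zeta$ |
| $u^2,uv$ | $yz$ | $yz$ | $yz$ | $yz$ |
| $v^2,uv$ | $xy$ | $xy$ | $xy$ | $xy$ |

Since $\tau(CUCU)\le\tau(C^2U^2)$, we have $0\le\zeta\le\kappa$.

By (6.2), (6.4), (6.8) and the table in §6.1, each term of (6.6) is now an explicit sum over the four summands $\mathbb R,\mathfrak g,Y_+,Y_-$. Insert (6.7) and collect terms, using $N^2=\nu^2+4k+4$. The result is
$$\frac{(N^2-4)(N^2-9)}A\,\mathcal E_4=c_1x^2+c_2z^2+c_3y(x+z)+c_4y^2+c_5\kappa+c_6\zeta,\tag{6.9}$$
where
$$\begin{aligned}c_1&=2k^2\nu^2+\tfrac12(11k^3-15k\nu^2),\\ c_2&=k^2\nu^2+\nu^4+\tfrac12(3k^3-7k\nu^2),\\ c_3&=2\nu(k^2+4k\nu^2-5\nu^2),\\ c_4&=4k^2\nu^2+8\nu^4+k^3-13k\nu^2,\\ c_5&=(3\nu^2+k^2-k)(\nu^2-k)+(\nu^2+2k)\Big(k-3+\frac{6(k+2)}{N^2}\Big),\\ c_6&=(k^2-\nu^2)\Big(\frac{(N^2+8k+16)(N^2-9)}{4(N^2-4)}-N^2-9+\frac{12}{N^2}\Big).\end{aligned}$$

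*Checks on the arithmetic.*

- The result is symmetric under $(\nu,y)\mapsto(-\nu,-y)$, although the curve treats $p$ and $q$ differently.
- For $p=1$ it gives $\mathcal E_4=2k^2\tau((U-C)^2)^2/((N+1)(N+2)(N+3))$. This is the obstruction found in [LZ], up to the normalizing factor $12$.
- For $p=q=2$, $C=\mathrm{diag}(1,-1,0,0)$ and $U=\mathrm{diag}(0,0,1,-1)$, the five terms of (6.6) are $A$ times $-\frac3{16},-\frac{21}{32},\frac{87}{112},\frac{313}{224},-\frac{39}{32}$. Their sum $\frac{25}{224}A$ agrees with (6.9).

### 6.4 Positivity

For $p=q=2$,
$$(c_1,\dots,c_6)=\big(\tfrac{297}2,\tfrac{81}2,0,27,-\tfrac{27}4,-\tfrac{579}4\big).$$
So (6.9) is at least $\frac12(297x^2-303xz+81z^2)$. This form is positive definite, because $303^2<4\cdot297\cdot81$.

In all other cases $k\ge7$ and $2|\nu|\le k-3$. Using $N^2-4\ge4k$, we obtain
$$c_5\ge k^2\nu^2-k^3+3k^2-6k+3\nu^4-3(k+1)\nu^2,\qquad c_6\ge-k^2\big(k+\tfrac34\nu^2+13\big).$$
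Now $k^2\nu^2/4\ge\nu^4$, and for $k\ge7$,
$$2k^3-10k^2-6k\ge\tfrac34(k+1)(k-3)^2\ge3(k+1)\nu^2.$$
Since $0\le\zeta\le\kappa$, it follows that
$$c_5\kappa+c_6\zeta\ge c_0\kappa,\qquad c_0=4\nu^4-4k^3.$$

Next, $4\nu^4-13k\nu^2+2k^3\ge0$ gives $c_4-c_0\ge k^2(k+4\nu^2)$. Also $|c_3|\le2|\nu|k(k+4\nu^2)$. Completing the square in $y$,
$$c_3y(x+z)+(c_4-c_0)y^2\ge-(k\nu^2+4\nu^4)(x+z)^2.$$
Finally, $2|\nu|\le k-3$ implies $k^2\nu^2\ge4\nu^4+\frac92k\nu^2$ and $2k\nu^2\le\frac12k^3$. Hence (6.9) is at least
$$\nu^4(2x-z)^2+\tfrac12k^3(11x^2-9xz+3z^2),$$
which is positive unless $C=U=0$.

So Lemma 5(1) holds for Grassmannians. All cases of §2.2 are now covered, and Theorem 1 is proved. ∎

## References

- [BH] J. Bonifacio, K. Hinterbichler, *Bootstrap bounds on closed Einstein manifolds*, JHEP (2020).
- [BHMW] W. Batat, S. J. Hall, T. Murphy, J. Waldron, *Rigidity of $SU_n$-type symmetric spaces*, arXiv:2102.07168.
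- [FL] H. Fang, Y. Li, *On the rigidity of generalized cylinders*, arXiv:2611.33641.
- [HSS1] S. J. Hall, P. Schwahn, U. Semmelmann, *On the rigidity of the complex Grassmannians*, Trans. Amer. Math. Soc. (2025); see also arXiv:2403.04681.
- [HSS2] S. J. Hall, P. Schwahn, U. Semmelmann, *Sandwich operators and Einstein deformations of compact symmetric spaces related to Jordan algebras*, arXiv:2412.08770.
- [K1] N. Koiso, *Rigidity and stability of Einstein metrics: the case of compact symmetric spaces*, Osaka J. Math. 17 (1980), 51–73.
- [K2] N. Koiso, *Rigidity and infinitesimal deformability of Einstein metrics*, Osaka J. Math. 19 (1982), 643–668.
- [Kr] K. Kröncke, *Rigidity and infinitesimal deformability of Ricci solitons*, arXiv:1408.6751.
- [LLW] H. Li, Y. Li, B. Wang, *On the structure of Ricci shrinkers*, J. Funct. Anal. 280 (2021).
- [LZ] Y. Li, W. Zhang, *Rigidity of complex projective spaces in Ricci shrinkers*, arXiv:2203.07762.
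- [PS] F. Podestà, A. Spiro, *On moduli spaces of Ricci solitons*, arXiv:1302.4307.
- [SS] P. Schwahn, U. Semmelmann, *Einstein metrics, their moduli spaces and stability*, arXiv:2507.18463.
- [SW] U. Semmelmann, G. Weingart, *Stability of compact symmetric spaces*, J. Geom. Anal. 32 (2022).
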